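\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\fl{{\mathfrak l}}
\def\Gon{\operatorname{Gon}}

\begin{document}
\title[Points of low degree on curves of small rank]{Points of low degree on curves of small rank\\ and on modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Coleman-type bound for the number of points of any degree $d$ on a curve whose gonality is large compared with $d$ times its Mordell--Weil rank, and we use the same method to describe the points of low degree on $X_0(p)$ and $X_1(p)$.
\end{abstract}

\maketitle \setcounter{section}{-1}
\section{Introduction}

Let $X$ be a smooth projective geometrically irreducible curve of positive genus $g$ over a number field $K$. We write $J$ for its Jacobian, $X^{(d)}$ for its $d$-th symmetric power, and $\Gon(X)$ for the least degree of a non-constant function on $X$ over $\overline K$. A {\it closed point of degree $d$} is a Galois orbit of $d$ points of $X(\overline K)$.

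By a theorem of Frey \cite{Fr}, there are only finitely many closed points of degree at most $d$ when $\Gon(X)>2d$. Jeon \cite{J} found exactly which modular curves $X_0(N)$ have infinitely many cubic points. Both results rest on Faltings' theorem. When the set of points is finite, they do not say how many points there are or what they are.

For $d=1$, Chabauty's method addresses the first question. Let $K=\Q$, suppose that the rank $r$ of $J(\Q)$ is less than $g$, and let $\ell>2g$ be a prime of good reduction. Coleman \cite{Co} proved that $|X(\Q)|\leq|X(\F_\ell)|+2g-2$, and Stoll \cite{St} replaced $2g-2$ by $2r$. For $d>1$, the $\ell$-adic equations may define a set of positive dimension. Siksek \cite{Si} gave a transversality criterion that excludes this near a given point, and the bounds of Park \cite{Pa} require a hypothesis on that set. Caro and Pasten \cite{CP} treated the case $d=2$, $r\leq1$, for large $\ell$.

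We obtain a bound in every degree from a numerical hypothesis alone. Let $\fl$ be a prime of $K$ at which $X$ has good reduction. Let $k$ be its residue field, $\ell$ the characteristic of $k$, and $e$ the ramification index of $\fl$ over $\ell$. Let $\gamma$ be the least degree of a non-constant function over $k$ on the reduction $X_k$, and put
$$B(\fl)=\max\left\{\frac{\gamma}{1+e\log_\ell\gamma},\ \min\Big(\gamma,\frac{\ell}{e+1}\Big)\right\}.$$
For all but finitely many $\fl$, one has $B(\fl)\geq\Gon(X)$.

\begin{Thm}\label{main}
Let $r$ be the rank of $J(K)$, and suppose that $2(r+1)d\leq B(\fl)$. Then $X$ has at most
$$|X_k^{(d)}(k)|+r$$
closed points of degree $d$, and at most $\sum_{i=1}^d|X_k^{(i)}(k)|+r$ closed points of degree at most $d$.
\end{Thm}

In a family of quadratic twists the term coming from $k$ disappears. The next statement is an analogue in degree $d$ of Stoll's theorem \cite{St} on rational points of twists.

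\begin{Thm}\label{twist}
Let $\iota$ be an involution of $X$ over $K$. For $\delta\in K^\times/K^{\times2}$, let $X^\delta$ be the twist of $X$ by $\iota$ and $\delta$, and let $r_\delta$ be the rank of the part of its Mordell--Weil group on which $\iota=-1$. For all but finitely many $\delta$, the following holds. If $2(r_\delta+1)d\leq\Gon(X)$, then at most $2r_\delta$ closed points of $X^\delta$ of degree at most $d$ fail to be stable under $\iota$.
\end{Thm}

On modular curves the method identifies the points. Let $p\geq5$ be prime, let $w_p$ be the Atkin--Lehner involution, and put $X_0^+(p)=X_0(p)/w_p$. A newform $f$ of weight 2 on $\Gamma_0(p)$ with $w_pf=f$ has $L(f,1)=0$ because of the sign of its functional equation. Let $\rho(p)$ be the number of all the {\it other} normalized newforms $f\in S_2(\Gamma_1(p))$ with $L(f,1)=0$.

\begin{Thm}\label{modular} Let $p\geq 5$ be prime.
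\begin{enumerate}
\item[(a)] A non-cuspidal closed point of $X_0(p)$ of degree at most
$$\frac{p+1}{1440\,(\rho(p)+1)^2\log p}$$
is stable under $w_p$.
\item[(b)] A non-cuspidal closed point of $X_1(p)$ of degree at most
$$\frac{p^2-1}{2880\,(\rho(p)+1)^2\log p}$$
is the only closed point in its fibre over $X_0^+(p)$.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{cor} Let $E$ be an elliptic curve over a number field of degree $d$.
\begin{enumerate}
\item[(a)] If $960(\rho(p)+1)^2\log p\leq p+1$ and $E$ has a rational point of order $p$, then $p\leq3d+1$.
\item[(b)] Suppose that $d$ is odd and $\rho(p)\leq p^{1/4}$. If $E$ has a rational $p$-isogeny, then $p\ll_\varepsilon d^{2+\varepsilon}$. If $E$ has a rational point of order $p$, then $p\ll_\varepsilon d^{2/3+\varepsilon}$.
\item[(c)] If $4320(\rho(p)+1)^2\log p\leq p+1$, then $X_0(p)$ has no closed point of degree $3$.
\end{enumerate}
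\end{Cor}

Curves with complex multiplication show that the bound in (a) and the exponents in (b) cannot be improved. The three theorems are unconditional. However, we have not been able to remove the hypotheses on $\rho(p)$ from the corollary, and the known non-vanishing theorems are far too weak to supply them for all large $p$. In particular, an unconditional linear bound for torsion primes is not proved here.

The closest earlier work on the modular side is that of Derickx and Stoll \cite{DS}. They deduce $p\leq3d+1$ for large $d$, and $p=o(d)$ for odd $d$, from conjectures on the sparsity of the same newforms. We take from them, and from \cite{DKSS}, the plan of combining an Eichler--Shimura operator with a gonality bound. A gonality bound controls the {\it degree} of a function, so this plan needs Hecke relations with small coefficients. The new ingredient, on which all three theorems depend, is Theorem \ref{support}. It bounds from below the {\it number} of zeros and poles of a function whose divisor reduces to zero, whatever their multiplicities are.

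\section{Preliminaries}

Divisors are formal sums of geometric points, and a closed point is identified with the sum of its geometric points. We write $s(W)$ for the number of geometric points in the support of a divisor $W$.

Let $\fl$ be a prime of good reduction, and extend it to $\overline K$. Reducing points gives a homomorphism $W\mapsto\overline W$ to the divisors on $X_{\overline k}$. If $W$ is defined over $K$, then $\overline W$ is defined over $k$.

Let $F$ be the completion of $K$ at $\fl$, with uniformizer $\pi$ and valuation $v$, so that $v(\pi)=1$ and $v(\ell)=e$. The special fibre of the smooth model extends $v$ to a discrete valuation of $F(X)$, with uniformizer $\pi$ and residue field $k(X_k)$. If $v(f)=0$, then
\begin{equation}\label{red}
\operatorname{div}(\overline f)=\overline{\operatorname{div}(f)}.
\end{equation}

The line bundles of degree $\Gon(X)-1$ with two independent sections form a closed subscheme of a proper relative Picard scheme. Its generic fibre is empty, hence so are almost all of its fibres. This proves the assertion that $B(\fl)\geq\Gon(X)$ for almost all $\fl$.

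Now let $Y$ be $X_0(p)$ or $X_1(p)$, with $p\geq5$, and let $\mu$ be its degree over the $j$-line. Thus $\mu=p+1$ or $\mu=(p^2-1)/2$. A non-cuspidal point is a pair $(E,t)$, where $t$ is a subgroup or a point of order $p$. For $n$ and $a$ prime to $p$, put
$$T_n(E,t)=\sum_{C\subset E,\ |C|=n}(E/C,\,t\bmod C),\qquad \langle a\rangle(E,t)=(E,at).$$
These correspondences are defined over $\Q$. The degree of $T_n$ is the sum $\sigma(n)$ of the divisors of $n$, and $\langle a\rangle$ is the identity on $X_0(p)$.

The curve $Y$ has good reduction at $3$. With the above conventions, the Eichler--Shimura relation (see \cite{DI}) says that $T_3$ reduces to the correspondence
$$x\mapsto{\rm Frob}(x)+3\langle3\rangle{\rm Frob}^{-1}(x).$$
Since the reduction of a rational divisor is fixed by Frobenius, we have the following.

\begin{Lem}\label{ES}
For every divisor $W$ on $Y$ defined over $\Q$, the divisor $(T_3-1-3\langle3\rangle)W$ reduces to zero modulo $3$.
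\end{Lem}

The Jacobian of $Y$ is isogenous over $\Q$ to the product of the abelian varieties $A_f$, one for each Galois orbit of newforms on $Y$. The Hecke operators act on $A_f$ through a number field whose degree is the size of that orbit.

\begin{Thm}[{Kato \cite[Corollary 14.3]{Ka}}]\label{Kato}
If $f$ is a newform of weight $2$ with $L(f,1)\neq0$, then $A_f(\Q)$ is finite.
\end{Thm}

The next lemma is Ogg's count of supersingular points \cite{O}; compare \cite{Po}.

\begin{Lem}\label{gon}
A non-constant function on $Y_{\F_3}$ has degree at least $\mu/60$.
\end{Lem}
\begin{proof}
The curve $E:y^2=x^3-x$ over $\F_3$ is supersingular, has $12$ geometric automorphisms, and the square of its Frobenius is $-3$. So there are at least $\mu/6$ points $x=(E,t)$ in $Y(\overline\F_3)$, and each satisfies ${\rm Frob}^2(x)=\langle3\rangle x$.

Let $h\in\F_3(Y)$ have degree $n>0$. The maps $h^9$ and $h\circ\langle3\rangle$ to $\P^1$ agree at all these points. They have different degrees $9n$ and $n$, so they agree at no more than $10n$ points.
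\end{proof}

We also need to know that Hecke operators do not annihilate non-cuspidal divisors. For polynomials in a single $T_q$, this is in \cite[Section 2]{DS}, and our proof follows the same idea.

\begin{Lem}\label{inj}
Let $T=cT_n+\sum_{i<n}\sum_a c_{i,a}\langle a\rangle T_i$, with integer coefficients, $c\neq0$ and $n<p$. If $W\neq0$ is a divisor on $Y_\C$ with no cusp in its support, then the same is true of $TW$.
\end{Lem}
\begin{proof}
Fix an isogeny class that meets the support of $W$. We attach a positive integer $\nu(E)$ to each curve $E$ in it. In the CM case, $\nu(E)$ is the conductor of $\operatorname{End}(E)$. Otherwise we fix a curve $E_0$ in the class, and $\nu(E)$ is the degree of a generator of $\operatorname{Hom}(E_0,E)\cong\Z$. We claim the following.
\begin{enumerate}
\item[(1)] If $E\to E'$ has degree $i$, then $\nu(E')\leq i\,\nu(E)$.
\item[(2)] Every $E$ has an isogeny $E\to E'$ of degree $n$ with $\nu(E')=n\,\nu(E)$.
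\item[(3)] If $\nu(E')=nm$, then at most one subgroup $C\subset E'$ of order $n$ satisfies $\nu(E'/C)\leq m$.
\end{enumerate}

In the non-CM case, (1) is clear. For (2), note that a cyclic subgroup of $E_0$ of order $m$ lies in one of order $nm$. In (3), composing $E'\to E'/C$ with a minimal isogeny to $E_0$ must give a generator of $\operatorname{Hom}(E',E_0)$. Its kernel is cyclic, so it has only one subgroup of order $n$.

In the CM case, write $\cO_m$ for the order of conductor $m$. If $\operatorname{End}(E)=\cO_m$ in (1), then $i\cO_m\subset\operatorname{End}(E')$, which proves (1). Every invertible $\cO_m$-lattice has the form $\cO_m\Lambda'$ for an invertible $\cO_{nm}$-lattice $\Lambda'$, and $[\cO_m\Lambda':\Lambda']=n$. The dual of $\C/\Lambda'\to\C/\cO_m\Lambda'$ gives (2). In (3), write $E'=\C/\Lambda'$. By (1) we have $\nu(E'/C)=m$, so the lattice of $E'/C$ contains $\cO_m\Lambda'$. The two are equal because both contain $\Lambda'$ with index $n$.

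Among the points of the support of $W$ in this class, choose $x=(E,t)$ with $m=\nu(E)$ maximal. Take $\phi:E\to E'$ as in (2), and put $y=(E',\phi(t))$. By (1), the terms with $i<n$ contribute nothing to the coefficient of $y$ in $TW$.

Suppose that $y$ occurs in $T_nx_1$, where $x_1=(E_1,t_1)$ is in the support of $W$. Then there is an isogeny $\phi_1:E_1\to E'$ of degree $n$ with $\phi_1(t_1)=\phi(t)$. By (3), the duals of $\phi$ and $\phi_1$ have the same kernel. Hence some isomorphism $E\to E_1$ takes $nt$ to $nt_1$, and $x_1=x$. The coefficient of $y$ in $TW$ is therefore a positive multiple of $c$ times the coefficient of $x$ in $W$.
\end{proof}

\section{Principal divisors that reduce to zero}

We return to an arbitrary curve $X$ over $K$ and a prime $\fl$ of good reduction. The idea of this section is to take the $\fl$-adic logarithm of a function and reduce its leading term. The polar coefficients of the logarithm are power sums. They satisfy a linear recurrence whose length depends only on the number of zeros and poles.

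\begin{Thm}\label{support}
Let $W\neq0$ be a principal divisor on $X$, defined over $K$, with $\overline W=0$. Then $s(W)>B(\fl)$.
\end{Thm}

We begin by normalizing a function with divisor $W$.

\begin{Lem}\label{normal}
There are an integer $m>e$ and a function $f=1+\pi^mh\in F(X)$ such that $\operatorname{div}(f)$ is a positive multiple of $W$, $v(h)=0$, and $\overline h\in k(X_k)$ is not constant.
\end{Lem}
\begin{proof}
Choose $f$ with divisor $W$ and $v(f)=0$. By \eqref{red}, $\overline f$ is constant, so after scaling we have $v(f-1)>0$. Replacing $f$ by $f^{\ell^a}$ with $a$ large, we get $v(f-1)>e$.

The numbers $v(cf-1)$, for $c\in F^\times$, are bounded above. Otherwise $f$ would be a $v$-adic limit of elements of the complete field $F$, and so would be constant. Scale $f$ so that $m=v(f-1)$ is maximal, and write $f=1+\pi^mh$. If $\overline h$ were the reduction of a constant $b\in F$, then dividing $f$ by $1+\pi^mb$ would increase $m$.
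\end{proof}

For $x\in X_k(\overline k)$, let $s_x$ be the number of points of the support of $W$ that reduce to $x$.

\begin{Lem}\label{pole}
If $\overline h$ has a pole of order $n\geq1$ at $x$, then $s_x>0$ and
$$\lfloor n/s_x\rfloor\leq v(n).$$
\end{Lem}
\begin{proof}
Let $R$ be the ring of integers of the completed maximal unramified extension of $F$. The completed local ring at $x$ of the smooth model over $R$ is $R[[z]]$. If $s_x=0$, then $f$ is a unit in this ring. In that case $h\in R[[z]]$, and $\overline h$ has no pole at $x$. So $s=s_x>0$.

Let $z_1,\dots,z_s$ be the coordinates of the zeros and poles of $f$ in the residue disc of $x$, and let $w_1,\dots,w_s$ be their multiplicities. Since $\overline W=0$, we have $\sum w_i=0$. By Weierstrass preparation,
\begin{equation}\label{prep}
f=u(z)\prod_{i=1}^s(z-z_i)^{w_i}=u(z)\prod_{i=1}^s(1-z_i/z)^{w_i},\qquad u\in R[[z]]^\times.
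\end{equation}

Let $\mathcal A$ be the $\pi$-adic completion of $R[[z]][1/z]$. Then $\mathcal A/\pi\mathcal A=\overline k((z))$, we have $h\in\mathcal A$, and $h$ reduces to the Laurent expansion of $\overline h$ at $x$. For each Galois orbit of the $z_i$ over $R[1/\pi]$, the product of the factors $1-z_i/z$ lies in $1+\pi R[1/z]$. Hence $u\equiv1\pmod\pi$.

The logarithmic series defines a homomorphism $1+\pi\mathcal A\to\mathcal A[1/\pi]$. Since $m>e$, for $j\geq2$ we have $jm-v(j)\geq jm-e(j-1)\geq m+1$. Therefore
\begin{equation}\label{log}
\log f\equiv\pi^mh\pmod{\pi^{m+1}\mathcal A}.
\end{equation}

Put $S_j=\sum_iw_iz_i^j\in R$, so that $S_0=0$. The series $\log u$ contains no negative power of $z$. So by \eqref{prep}, the coefficient of $z^{-j}$ in $\log f$ is $-S_j/j$ for $j\geq1$. Comparing with \eqref{log}, we obtain
\begin{equation}\label{val}
v(S_j)\geq m\quad\text{for all }j\geq0,\qquad v(S_n)=m+v(n).
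\end{equation}

On the other hand, $\prod_i(z-z_i)=z^s+a_1z^{s-1}+\dots+a_s$ with all $a_i\in\pi R$, and
$$S_j=-a_1S_{j-1}-\dots-a_sS_{j-s}\qquad(j\geq s).$$
By induction, the first part of \eqref{val} gives $v(S_j)\geq m+\lfloor j/s\rfloor$ for all $j\geq0$. Taking $j=n$ and using the second part proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{support}]
Put $s=s(W)$ and $D=\deg\overline h$, so that $D\geq\gamma$. By Lemma \ref{pole}, a pole of $\overline h$ of order $n$ at $x$ satisfies
$$n<s_x(1+v(n))\leq s_x(1+e\log_\ell D).$$
Summing over the poles gives $s>D/(1+e\log_\ell D)$. The function $t/(1+e\log_\ell t)$ is increasing for $t\geq3$, so $s>\gamma/(1+e\log_\ell\gamma)$ if $\gamma\geq3$. If $\gamma\leq2$, the same inequality follows from $s\geq2$.

It remains to show that $s>\gamma$ when $\ell\geq(e+1)s$. Suppose that the order $n$ of a pole is exactly divisible by $\ell^a$, with $a\geq1$. Then
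$$n\geq(e+1)^as\geq(ea+1)s_x,$$
which contradicts Lemma \ref{pole}. So $v(n)=0$, and Lemma \ref{pole} gives $n<s_x$. Summing over the poles, we get $\gamma\leq D<s$.
\end{proof}

\section{Curves of small rank}

Theorem \ref{support} will be used in the following form.

\begin{Lem}\label{indep}
Let $Z_1,\dots,Z_n$ be linearly independent divisors on $X$, defined over $K$, with $\overline Z_i=0$. If their supports together contain at most $B(\fl)$ points, then their classes are linearly independent in $J(K)$.
\end{Lem}
\begin{proof}
Each $Z_i$ has degree zero. A non-trivial relation among the classes would give a non-zero principal divisor $W=\sum c_iZ_i$ with $\overline W=0$ and $s(W)\leq B(\fl)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A closed point of degree $i$ reduces to an element of $X_k^{(i)}(k)$. Sort the closed points of degree at most $d$ according to their reductions, and choose one representative from each class. It suffices to show that at most $r$ points are left over.

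Suppose that $x_1,\dots,x_{r+1}$ are left over, and let $y_i$ be the representative of the class of $x_i$. The divisors $x_i-y_i$ reduce to zero. They are linearly independent, because $x_i$ occurs in only one of them. Their supports contain at most $2(r+1)d\leq B(\fl)$ points. By Lemma \ref{indep}, $J(K)$ has rank at least $r+1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twist}]
Choose a finite set $S$ of primes of $K$ such that every $\fl\notin S$ has the following properties: it is unramified over $\Q$, its residue characteristic is at least $3\Gon(X)$, and $X$ has good reduction at $\fl$ with geometric gonality at least $\Gon(X)$. All but finitely many classes $\delta$ have odd valuation at some $\fl\notin S$. Fix such a $\delta$, put $L=K(\sqrt\delta)$, and let $\mathfrak L$ be the prime of $L$ above $\fl$. It has $e=2$, so the curve $X_L$ satisfies $B(\mathfrak L)\geq\Gon(X)$.

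Identify $X^\delta$ with $X$ over $L$. Let $\tau$ be an element of the inertia group at $\fl$ that acts non-trivially on $L$. If $x$ is a closed point of $X^\delta$, then on $X$ we have $\tau x=\iota x$. Inertia does not change reductions, so $x-\iota x$ reduces to zero.

Suppose that there are $r_\delta+1$ distinct pairs $\{x_i,\iota x_i\}$ with $x_i\neq\iota x_i$ and $\deg x_i\leq d$. Lemma \ref{indep}, applied over $L$, shows that the classes of the divisors $x_i-\iota x_i$ are linearly independent. On $X^\delta$ these classes are defined over $K$, and $\iota$ acts on them by $-1$. This contradicts the definition of $r_\delta$.
\end{proof}

\section{Points of low degree on modular curves}

In this section $K=\Q$, $\fl=3$, and $Y$ is $X_0(p)$ or $X_1(p)$. Put $M=\rho(p)+1$. In Section 3 we needed two points with the same reduction. Here Lemma \ref{ES} provides divisors that reduce to zero, and the Hecke operators produce many of them from a single point.

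\begin{Lem}\label{stable}
Let $\alpha=w_p$ if $Y=X_0(p)$, and let $\alpha$ be any $\langle a\rangle$ if $Y=X_1(p)$. If $x$ is a non-cuspidal closed point of $Y$ of degree
$$d\leq\frac{\mu}{720M^2\log\mu},$$
then $\alpha x=x$.
\end{Lem}
\begin{proof}
Since $d\geq1$, the hypothesis implies that $M<p$ and $\mu\geq720$. Suppose that $Z=\alpha x-x$ is not zero, and consider its class in $\bigoplus_fA_f(\Q)\otimes\Q$.

If $Y=X_0(p)$, then $w_pZ=-Z$, so the components with $w_pf=f$ vanish. If $Y=X_1(p)$, then $Z$ pushes forward to zero on $X_0(p)$, so the components with trivial character vanish. By Theorem \ref{Kato}, so do the components for which some conjugate of $f$ has non-zero central value. The remaining Galois orbits contain at most $\rho(p)$ newforms in total. The Hecke operators act on the corresponding components through a $\Q$-algebra of dimension at most $\rho(p)<M$. Hence there are integers $c_1,\dots,c_M$, not all zero, such that $\sum c_nT_nZ$ is principal.

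Put
$$W=(T_3-1-3\langle3\rangle)\sum_{n=1}^Mc_nT_nZ.$$
This divisor is principal and is defined over $\Q$. It reduces to zero by Lemma \ref{ES}, and it is non-zero by two applications of Lemma \ref{inj}. Moreover $\sum_{n\leq M}\sigma(n)=\sum_{j\leq M}j\lfloor M/j\rfloor\leq M^2$, so
$$s(W)\leq6\cdot M^2\cdot2d\leq\frac{\mu}{60\log\mu}.$$
On the other hand, Theorem \ref{support} and Lemma \ref{gon} give
$$s(W)>\frac{\mu/60}{1+\log_3(\mu/60)}>\frac{\mu}{60\log\mu},$$
a contradiction.
\end{proof}

We recall the ramification of $X_1(p)\to X_0(p)$. A non-cuspidal geometric fibre is an orbit of the operators $\langle a\rangle$. It has $(p-1)/2$ points, except above the elliptic points. These are the points $(E,\ker\varpi)$ with $j(E)\in\{0,1728\}$ and $\varpi\in\operatorname{End}(E)$ of degree $p$. For each of the two values of $j$, there are either no such points or two of them. In the latter case they are interchanged both by complex conjugation and by $w_p$. So they form a $w_p$-stable closed point of degree $2$, whose preimage in $X_1(p)$ has $(p-1)/3$ geometric points if $j=0$, and $(p-1)/2$ if $j=1728$.

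\begin{proof}[Proof of Theorem \ref{modular}]
For both curves we have $\log\mu\leq2\log p$. So (a) follows from Lemma \ref{stable}.

Let $x$ be as in (b), of degree $d$. By Lemma \ref{stable} it is stable under every $\langle a\rangle$, so it is the whole preimage of its image $x_0$ in $X_0(p)$. We must show that $w_px_0=x_0$. This was noted above when $x_0$ is elliptic. Otherwise $x_0$ has degree $2d/(p-1)$, and (a) applies.
\end{proof}

\begin{Lem}\label{odd}
A non-cuspidal closed point of $X_0(p)$ that has odd degree and is stable under $w_p$ has degree at least the class number of $\Q(\sqrt{-p})$.
\end{Lem}
\begin{proof}
An involution of a set of odd size has a fixed point. A fixed point of $w_p$ corresponds to a curve with an endomorphism of square $-p$ (see \cite{O}). The degree of its $j$-invariant is the class number of an order in $\Q(\sqrt{-p})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
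In (a) and (b), the curve $E$ gives a non-cuspidal closed point $x$ whose degree divides $d$.

(a) Suppose that $\deg x<(p-1)/3$. By the hypothesis on $\rho(p)$, Theorem \ref{modular}(b) applies, so $x$ is the whole preimage of a closed point of $X_0(p)$. Every such preimage has at least $(p-1)/3$ geometric points, a contradiction.

(b) By Siegel's theorem, the class number of $\Q(\sqrt{-p})$ is $\gg_\varepsilon p^{1/2-\varepsilon}$. Let $x$ lie on $X_0(p)$. Either its degree exceeds the bound in Theorem \ref{modular}(a), which is $\gg p^{1/2}/\log p$, or Lemma \ref{odd} applies to it. In both cases $d\gg_\varepsilon p^{1/2-\varepsilon}$.

Now let $x$ lie on $X_1(p)$. Either its degree exceeds the bound in Theorem \ref{modular}(b), which is $\gg p^{3/2}/\log p$, or $x$ is the whole preimage of a $w_p$-stable closed point $x_0$ of $X_0(p)$. In the second case $x_0$ has odd degree, so it is not elliptic, and $\deg x=\frac{p-1}2\deg x_0$. By Lemma \ref{odd}, in both cases $d\gg_\varepsilon p^{3/2-\varepsilon}$.

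(c) The cusps of $X_0(p)$ are rational. By Theorem \ref{modular}(a) and Lemma \ref{odd}, a closed point of degree $3$ would force $\Q(\sqrt{-p})$ to have class number at most $3$. This implies $p\leq907$ (see \cite{Wa}), whereas the hypothesis gives $p>4320$.
\end{proof}

\end{document}
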